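\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Id}{Id}
\allowdisplaybreaks

\title{\bf Boundary regularity for elliptic systems with Dini coefficients\\ and the sharp dimension of the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem for nonlinear elliptic systems
\[-\diverg a(\cdot,u,Du)=b(\cdot,u,Du)\qquad\text{in }\Omega\subset\R^n\]
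with $p$-growth, a right-hand side of natural growth and the usual smallness condition. For all $n\ge2$ and $p>1$ we prove that $Du$ is continuous near $\Hm^{n-1}$-almost every boundary point as soon as the data are Dini continuous. The Dini condition cannot be weakened. For H\"older continuous data we bound the Hausdorff dimension of the singular set, at the boundary and in the interior. If $p=2$, these bounds are optimal for every $n\ge3$ and every H\"older exponent $\alpha\in(0,1)$.

\smallskip
\emph{Mathematics Subject Classification (2020):} 35J57, 35B65
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, and let $u\in u_0+W^{1,p}_0(\Omega,\R^N)$ be a weak solution of
\begin{equation}\label{DP}
-\diverg a(\cdot,u,Du)=b(\cdot,u,Du)\qquad\text{in }\Omega .
\end{equation}
A point of $\overline\Omega$ is called regular if $Du$ is continuous on a relative neighborhood of it. The other points form the closed set $\Sing_{Du}$. For data which are H\"older continuous with exponent $\alpha$, regular points are characterized up to the boundary by the smallness of an excess \cite{Gro,Ham,Beck07}; see \cite{DG,Wolf} for Dini coefficients in the interior. It follows that $\Sing_{Du}$ is a Lebesgue null set. This says nothing about $\partial\Omega$, where singularities do occur \cite{Gia}.

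The known approach to regular boundary points goes through fractional differentiability of $Du$. In this way Mingione \cite{Min1,Min2} bounded the dimension of the interior singular set by $n-2\alpha$ (for $p=2$, say), if $a$ is independent of $u$ or if $n\le4$. In the other cases the gain in codimension is limited by the exponent in Gehring's lemma. Duzaar, Kristensen and Mingione \cite{DKM} showed for homogeneous systems that almost every boundary point is regular if $\alpha>\frac12$ and either $a$ is independent of $u$ or $n\le p+2$. For $p=2$ they reached $\alpha>\frac12-\eps$, with $\eps$ depending on the structure constants. Beck \cite{Beck11} admitted right-hand sides of natural growth, for
\[p=2,\qquad n\in\{2,3,4\},\qquad \alpha\ge\tfrac12 .\]
Minimizers are treated in \cite{KM10}. Section~6 of \cite{Beck11} asks whether each of these three restrictions can be removed, and whether the dimension of the singular set really depends on $\alpha$. We answer these questions. The assumptions (H1)--(H3) and (B) are listed in Section~\ref{s2}.

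\begin{theorem}\label{A}
Let $n\ge2$, $p\in(1,\infty)$, and let $\omega$ be a modulus of continuity with $\int_0^1\omega(t)\,dt/t<\infty$. Let $\Omega$ and $u_0$ be of class $C^{1,\omega}$, and let $u$ be a weak solution of \eqref{DP} under (H1)--(H3) and (B). Suppose that $\|u\|_{L^\infty}\le M$ with $2(p-1)L_2M<\nu$, or that $L_2=0$. Then $\Hm^{n-1}$-almost every boundary point is regular.
\end{theorem}

For $p=2$ the smallness condition is the one in \cite{Beck11}. Some condition of this kind is needed, in view of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Riv}. In the H\"older case we put
\[d_m:=\max\Big\{n-2,\ \frac{m(n-2)}{n-2+2\alpha}\Big\},\qquad m\in\{n-1,n\}.\]

\begin{theorem}\label{B}
In the situation of Theorem~\ref{A} let $\omega(t)=\min\{1,t^\alpha\}$ with $\alpha\in(0,1]$. Then
\[\dim_\Hm(\Sing_{Du}\cap\,\partial\Omega)\le\max\{d_{n-1},n-p\}<n-1,\qquad
\dim_\Hm(\Sing_{Du}\cap\,\Omega)\le\max\{d_n,n-p\}.\]
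\end{theorem}

Since $d_n<n-2\alpha$ for $\alpha<1$, the interior bound improves Mingione's even for coefficients $a(x,z)$. Both theorems are sharp in the quadratic case.

\begin{theorem}\label{C}
Let $p=2$ and $b=0$. In each of the following cases there are $N$, smooth $\Omega$ and $u_0$, and coefficients satisfying (H1)--(H3), such that \eqref{DP} has a bounded weak solution with the stated property.
\begin{itemize}
\item[(i)] $n\ge2$, $\omega$ is any modulus with $\int_0^1\omega(t)\,dt/t=\infty$, and a relatively open piece of $\partial\Omega$ is singular.
\item[(ii)] $n\ge3$, $\omega(t)=\min\{1,t^\alpha\}$ with $\alpha\in(0,1)$, $d<d_{n-1}$ is given, and $\dim_\Hm(\Sing_{Du}\cap\,\partial\Omega)\ge d$.
\item[(iii)] $n$ and $\omega$ are as in (ii), $d<d_n$ is given, and $\dim_\Hm(\Sing_{Du}\cap\,\Omega)\ge d$.
\end{itemize}
Except in case (ii) with $\alpha>\frac12$, the coefficients can be taken independent of $u$.
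\end{theorem}

Thus the dependence on $\alpha$ is a property of the problem: as $\alpha\to0$, the optimal bounds tend to $n-1$ and to $n$.

\subsection*{Strategy of the proof:}

\emph{Freezing:} Where the scaled energy is small, we compare $u$ with the solution of a frozen system, in the manner of Campanato \cite{Cam}. The right-hand side is handled by truncation, as in \cite{Ark}. We use higher integrability of $Du$ minus a constant, rather than of $Du$. Therefore the Gehring exponent does not enter the final estimates, and no continuity of $u$ is needed.

\emph{Summation over a grid:} The frozen solution has square integrable second derivatives. Hence its excess decays \emph{on average} over a grid of small boundary cubes, although it need not decay in each of them. We iterate this along a tree of cubes. Comparison estimates were summed over grids by Kristensen and Mingione \cite{KM06}, and averaged excess estimates also underlie the recent dimension bound for quasiconvex integrals in \cite{DKMS}. These papers deduce fractional differentiability of $Du$. We do not pass through it, and so we avoid the threshold $\frac12$ of the trace theorem.

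\emph{Examples:} Homogeneous singular solutions go back to Ne\v cas \cite{Nec} and \v Sver\'ak--Yan \cite{SY}. We construct such solutions with almost critical blow-up, also at a flat boundary, and place copies of them on nested lattices. Superpositions of singularities were used for linear and quasilinear systems in \cite{Sou,JMS,Mal}, and for fully nonlinear equations by Chu \cite{Chu}.

\section{Structure conditions and notation}\label{s2}

A modulus of continuity is a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,1]$, $\omega\not\equiv0$, with $\omega(0)=0$. We write $\jb z=(1+|z|^2)^{1/2}$. For constants $0<\nu\le L$ and $L_2\ge0$ we assume:
\begin{itemize}
\item[\bf(H1)] $a$ and $D_za$ are continuous on $\overline\Omega\times\R^N\times\R^{nN}$, and $|a(x,u,z)|+\jb z|D_za(x,u,z)|\le L\jb z^{p-1}$;
\item[\bf(H2)] $D_za(x,u,z)\lambda\cdot\lambda\ge\nu\jb z^{p-2}|\lambda|^2$ for all $\lambda\in\R^{nN}$;
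\item[\bf(H3)] $|a(x,u,z)-a(\bar x,\bar u,z)|\le L\jb z^{p-1}\omega(|x-\bar x|+|u-\bar u|)$;
\item[\bf(B)] $b$ is a Carath\'eodory map and $|b(x,u(x),Du(x))|\le L+L_2|Du(x)|^p$ almost everywhere.
\end{itemize}
Test functions are taken from $W_0^{1,p}\cap L^\infty$.

\emph{Mean values:} We write $(g)_U$ for the mean of $g$ over $U$, and $\|g\|_{q,U}:=(|g|^q)_U^{1/q}$. Further, $x=(x',x_n)$, $\Gamma=\{x_n=0\}$, and $D'$ is the tangential gradient.

\emph{Auxiliary functions:} Let $V(z)=\jb z^{(p-2)/2}z$ and $\varphi_\xi(t)=(\jb\xi+t)^{p-2}t^2$. We use the standard relations (see \cite{DE})
\begin{equation}\label{V}
|V(z)-V(\xi)|^2\approx\varphi_\xi(|z-\xi|)\approx\big(a(x,u,z)-a(x,u,\xi)\big)\cdot(z-\xi)\approx|a(x,u,z)-a(x,u,\xi)|\,|z-\xi|
\end{equation}
and $\jb z^p\le c|V(z)-V(\xi)|^2+c\jb\xi^p$. For $s,t>0$ and $\tau\in[0,1]$ we have Young's inequalities
\begin{equation}\label{Y}
\frac{\varphi_\xi(s)}s\,t\le\eps\varphi_\xi(s)+c_\eps\varphi_\xi(t),\qquad \tau\jb\xi^{p-1}t\le\eps\varphi_\xi(t)+c_\eps\tau^2\jb\xi^p .
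\end{equation}

\emph{Three known results:} First, by \cite[Theorem 7]{DE} there is $\vartheta\in(0,1)$ such that, uniformly in $\xi$,
\begin{equation}\label{SP}
\big(\varphi_\xi(|w|/\rho)\big)_{B_\rho}\le c\,\|\varphi_\xi(|Dw|)\|_{\vartheta,B_\rho}\qquad\text{if }(w)_{B_\rho}=0 .
\end{equation}
By odd reflection this also holds on half-balls if $w=0$ on $\Gamma$.

The second is Gehring's lemma \cite[Chapter 6]{Giu}. Let $g\ge0$ be integrable, $h\ge0$ bounded, and $(g)_{B_\rho}\le c\|g\|_{\vartheta,B_{8\rho}}+(h)_{B_{8\rho}}$ for all balls $B_{8\rho}\subset B_r$. Then $\|g\|_{s,B_{r/2}}\le c(g)_{B_r}+c\|h\|_{s,B_r}$ for all $s>1$ close to $1$.

Third, for $g\in L^1(\R^n)$ and $0\le t<n$ we have \cite[Section 2.4]{EG}
\begin{equation}\label{dens}
\lim_{\rho\to0}\rho^{-t}\int_{B_\rho(x)}|g|\,dy=0\qquad\text{for $\Hm^t$-almost every }x .
\end{equation}

\section{Basic estimates for the solution}

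In this section and the next one $\omega$ satisfies the Dini condition. We may assume
\begin{equation}\label{N}
\omega(t)\ge\min\{1,t\},\qquad \omega(\lambda t)\le\lambda^{p/2}\omega(t)\quad\text{for }\lambda\ge1 .
\end{equation}
Indeed, we replace $\omega$ by $\min\{1,\omega(t)+t\}$ and then, if $p<2$, by $\omega(t^{p/2})$. In the H\"older case we replace $\alpha$ by $\min\{\alpha,p/2\}$. This does not affect Theorem~\ref{B}, because $d_{n-1}\le d_n\le n-p$ when $\alpha=p/2<1$.

\subsection{The model situation}

Near a boundary point we subtract $u_0$ and flatten $\partial\Omega$ by a volume preserving $C^{1,\omega}$-map. This preserves (H1)--(H3), with new constants. We obtain a solution of
\[-\diverg a(\cdot,u,Du)=f\quad\text{in }\mathcal D,\]
where $\mathcal D$ is a small upper half-ball centered on $\Gamma$, and $u=0$ on $\Gamma$. Near an interior point we let $\mathcal D$ be a ball, translated into $\{x_n>0\}$. In both cases either $f$ is bounded, or there are constants $0<K_0<K_1$ with
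\begin{equation}\label{small}
|u(x)-u(y)|\le K_0,\qquad K_1|f|\le a(\cdot,u,Du)\cdot Du+c\qquad\text{a.e. in }\mathcal D .
\end{equation}
To see this, choose $2M<K_0<K_1<\nu/((p-1)L_2)$. On a small neighborhood the oscillation of $u-u_0$ is at most $K_0$. In the original variables, (H1) and (H2) give
\[a(x,u,z)\cdot(z-Du_0)\ge\Big(\frac\nu{p-1}-\eps\Big)|z|^p-c_\eps ,\]
so \eqref{small} follows from (B). At the boundary \eqref{small} implies $|u|\le K_0$. In all cases $|f|\le c\jb{Du}^p$.

A set $U=U(x_0,r):=B_r(x_0)\cap\{x_n>0\}\subset\mathcal D$ is \emph{admissible} if it is a full ball (interior type) or if $x_0\in\Gamma$ (boundary type). We write $tU=U(x_0,tr)$. For the interior type let $Z_U=\R^{nN}$ and $\bar u_U=(u)_U$. For the boundary type let $Z_U=\R^N\otimes e_n$ and $\bar u_U=0$. The map $V$ is a bijection of $Z_U$. We define
\[E(U):=\min_{\xi\in Z_U}\|V(Du)-V(\xi)\|_{2,U},\qquad S(U):=1+\|V(Du)\|_{2,U},\qquad\delta(U):=r\,S(U)^{2/p}.\]
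Let $\xi_U$ be the minimizer, so that $V(\xi_U)$ is the projection of $(V(Du))_U$ onto $Z_U$. The excess of another map $v$ is denoted by $E_v$. Note that $E\le S$, $\jb{\xi_U}^p\le cS^2$ and $r\jb{\xi_U}\le c\delta$. If $U'\subset U$ is admissible with radius at least $\theta r$, then
\begin{equation}\label{nest}
E(U')+|V(\xi_{U'})-V(\xi_U)|\le c_\theta E(U),\quad S(U')\le S(U)+c_\theta E(U),\quad|\bar u_{U'}-\bar u_U|\le c_\theta\delta(U).
\end{equation}
Constants $c$ without subscript are independent of $U$ and $\theta$.

For a fixed admissible $U$ we drop the argument $U$ and put
\[a_0(z)=a(x_0,\bar u,z),\qquad\tau(x)=\omega(\delta+|u(x)-\bar u|),\qquad g=|V(Du)-V(\xi)|^2,\qquad F=E+\omega(\delta)S .\]
If $\delta\le1$, then $\delta\le\tau\le1$ and $|a(x,u(x),z)-a_0(z)|\le L\tau(x)\jb z^{p-1}$ on $U$.

\begin{lemma}\label{gehring}
There are $\delta_0\in(0,1]$ and $s\in(1,\frac n{n-1}]$ such that $\delta\le\delta_0$ implies
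\[\|\tau\|_{2s,U}\le c\,\omega(\delta),\qquad\|g\|_{s,U/2}\le cF^2 .\]
\end{lemma}

\begin{proof}
By \eqref{N} we have $\tau^2\le\omega(\delta)^2(1+|u-\bar u|/\delta)^p$. The Sobolev--Poincar\'e inequality gives $\|u-\bar u\|_{ps,U}\le c\delta$ for $s\le\frac n{n-1}$. This proves the first claim.

Let $U'=U(y,\rho)\subset U$ be admissible. Put $w=u-\bar u_{U'}-\xi(x-y)$ and $X=(a(\cdot,u,Du)-a(\cdot,u,\xi))\cdot Dw\approx g$. We claim that for some $\kappa<1$
\begin{equation}\label{abs}
|f||w|\le\kappa X+c\jb\xi^p|w| .
\end{equation}
This is clear if $f$ is bounded. Otherwise $|w|\le K_2:=(K_0+K_1)/2$ if $\delta_0$ is small. By (H1) and Young's inequality, $a(\cdot,u,Du)\cdot Du\le(1+\eps)X+c_\eps\jb\xi^p$. Hence \eqref{small} gives $K_2|f|\le\kappa X+c\jb\xi^p$, and \eqref{abs} follows.

Let $\eta\in C_c^\infty(B_\rho(y))$ be a standard cut-off function for $B_{\rho/2}(y)$, and $P=\max\{2,p\}$. Testing with $\eta^Pw$ and using \eqref{abs} and $\rho\jb\xi\le c\tau$, we get
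\[(1-\kappa)\int_{U'}\eta^PX\le c\int_{U'}\eta^{P-1}\frac{\varphi_\xi(|Dw|)}{|Dw|}\frac{|w|}\rho+c\int_{U'}\tau\jb\xi^{p-1}\Big(\eta^P|Dw|+\frac{|w|}\rho\Big).\]
We apply \eqref{Y}, the inequality $\eta^P\varphi_\xi(t/\eta)\le\varphi_\xi(t)$, and \eqref{SP}. The result is
\[(g)_{U'/2}\le c\|g\|_{\vartheta,U'}+cS^2(\tau^2)_{U'} .\]
If $U$ is of boundary type, extend $g$ and $\tau$ evenly across $\Gamma$, and observe that $|y_n|<2\rho$ implies $B_\rho(y)\subset B_{3\rho}(y',0)$ and $B_{6\rho}(y',0)\subset B_{8\rho}(y)$. Gehring's lemma now yields the second claim.
\end{proof}

\subsection{The frozen system}

Let $v\in u+W^{1,p}_0(U/2,\R^N)$ solve $\diverg a_0(Dv)=0$ in $U/2$. It exists by monotonicity. Testing with $v-u$ and using \eqref{V}, \eqref{Y}, we find
\begin{equation}\label{energy}
\|V(Dv)-V(\xi)\|_{2,U/2}\le cE .
\end{equation}
The next estimate is essentially known \cite{Cam,DKM}. We include a proof, since we need the excess on the right-hand side.

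\begin{lemma}\label{frozen}
We have $r\|D[V(Dv)]\|_{2,U/4}\le cE$. If $U$ is of boundary type, the trace of $V(Dv)$ on $\Gamma$ has values in $Z_U$.
\end{lemma}

\begin{proof}
Put $w=v-\xi x$, $Y=a_0(Dv)-a_0(\xi)$ and $W=V(Dv)$. Let $\Delta_h$ be the difference quotient in a coordinate direction $e$, which is tangential in the boundary case. Let $\eta$ be a cut-off function between $B_{r/4}(x_0)$ and $B_{r/2}(x_0)$. Testing with $\Delta_{-h}(\eta^2\Delta_hw)$ gives
\begin{equation}\label{dq}
c^{-1}\int\eta^2|\Delta_hW|^2\le-\int\Delta_hY\cdot(\Delta_hw\otimes D\eta^2)=\int Y\cdot\Delta_{-h}(\Delta_hw\otimes D\eta^2).
\end{equation}
With $H=\jb{Dv}+\jb{Dv(\cdot+he)}$ we have $|\Delta_hY|\le cH^{(p-2)/2}|\Delta_hW|$ and $|\Delta_hDv|\le cH^{(2-p)/2}|\Delta_hW|$.

If $p\ge2$, we use the middle term of \eqref{dq}, absorb, and let $h\to0$. Since $\jb{Dv}^{p-2}|Dw|^2\le\varphi_\xi(|Dw|)$, we obtain
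\begin{equation}\label{tan}
\int\eta^2|D_eW|^2\le cr^{-2}\int_{U/2}\varphi_\xi(|Dw|).
\end{equation}

If $p<2$, H\"older's inequality bounds the last term of \eqref{dq} by $C(1+\|\eta\Delta_hW\|_{L^2})$, with $C$ independent of $h$. Hence $\eta\Delta_hW$ is bounded in $L^2$, and $\Delta_{-h}(\Delta_hw\otimes D\eta^2)$ converges weakly in $L^p$. In the limit,
\[\int\eta^2|D_eW|^2\le c\int_{U/2}|Y|\big(r^{-1}\eta\jb{Dv}^{(2-p)/2}|D_eW|+r^{-2}|Dw|\big).\]
Here $|Y|^2\jb{Dv}^{2-p}+|Y||Dw|\le c\varphi_\xi(|Dw|)$, so \eqref{tan} holds again. By \eqref{energy} this settles the interior case.

In the boundary case we now know that $D'Dv$ and $D'[a_0(Dv)]$ are integrable on $U/4$. Hence so are $D_nD'v$ and, by the system, $D_n[a_0(Dv)e_n]$. By (H2), the map $z\mapsto(ze_1,\dots,ze_{n-1},a_0(z)e_n)$ is a $C^1$-diffeomorphism. Thus $Dv$ is absolutely continuous on almost every vertical line, up to $\Gamma$, where $D'v$ vanishes. The chain rule, the system, (H1) and (H2) give $|D_nD_nv|\le c|D'Dv|$. So $|D_nW|\le c|D'W|$, and both claims follow.
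\end{proof}

\begin{lemma}\label{comp}
For every $\eps>0$ there are $\delta_\eps>0$ and $c_\eps$ such that $\delta\le\delta_\eps$ implies
\[\|V(Du)-V(Dv)\|_{2,U/4}\le\eps E+c_\eps\,\omega(\delta)S .\]
\end{lemma}

\begin{proof}
Put $w=u-v$ and $G=|V(Du)-V(Dv)|^2$, and let $s'$ be the conjugate exponent of $s$. By \eqref{energy}, Lemmas~\ref{gehring} and~\ref{frozen}, and the Sobolev and Poincar\'e inequalities,
\begin{equation}\label{G}
(G)_{U/2}\le cE^2,\qquad\|G\|_{s,U/4}\le cF^2,\qquad\|w\|_{p,U/2}\le c\delta .
\end{equation}
For $\lambda>0$ we test both systems with $w_\lambda=w\min\{1,\lambda/|w|\}$. Since $|Dw_\lambda|\le\min\{1,\lambda/|w|\}|Dw|$, we get
\[c^{-1}\int_{\{|w|\le\lambda\}}G\le\int_{\{|w|>\lambda\}}\frac\lambda{|w|}G+\int_{U/2}\tau\jb{Du}^{p-1}|Dw|+\int_{U/2}|f||w_\lambda|=:|U/2|\,(T_1+T_2+T_3).\]
Fix $J\in\mathbb N$. At each point, the sum of $\lambda/|w|$ over all dyadic $\lambda<|w|$ is at most $2$. Hence $T_1\le cE^2/J$ for some $\lambda\in\{2^{-J-1},\dots,2^{-2J}\}$, which we fix. By \eqref{Y}, Lemma~\ref{gehring} and $\tau\le1$,
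\[T_2\le\eps E^2+c_\eps\big(\tau^2(S^2+g)\big)_{U/2}\le\eps E^2+c_\eps\omega(\delta)^2S^2+c_\eps\omega(\delta)^{2/s'}F^2 .\]
Next we use $|f|\le cg+c\jb\xi^p$, Poincar\'e's inequality, \eqref{Y} and \eqref{energy}:
\[T_3\le c\lambda E^2+c\delta\jb\xi^{p-1}\big(|Du-\xi|+|Dv-\xi|\big)_{U/2}\le(c2^{-J}+\eps)E^2+c_\eps\delta^2S^2 .\]
Finally, \eqref{G} with the inequalities of H\"older and Chebyshev gives $(G1_{\{|w|>\lambda\}})_{U/4}\le c(4^J\delta)^{p/s'}F^2$. The lemma follows if we take first $\eps$ and $1/J$, and then $\delta$, small enough.
\end{proof}

\subsection{A criterion for regular points}

For H\"older data a criterion of the following type is contained in \cite{Gro,Ham,Beck07}.

\begin{proposition}\label{epsreg}
For every $\Lambda$ there is $\eps_\Lambda>0$ such that $Du$ is uniformly continuous on $U/4$ whenever $S(U)+|\bar u_U|\le\Lambda$ and $E(U)+r\le\eps_\Lambda$.
\end{proposition}

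\begin{proof}
\emph{Step 1: Decay.} We claim that there is $c_\Lambda$ with the following property. For each $\theta\in(0,\frac18)$ we have $E_v(\theta U)\le c_\Lambda\theta E(U)$, provided that $S+|\bar u|\le\Lambda+1$ and $E$ is small in terms of $\theta$ and $\Lambda$.

Consider a sequence of sets of the same type with $0<E_k\to0$, rescaled to $U_*=B_1$ or $U_*=B_1^+$. Along a subsequence the frozen arguments $(x_k,\bar u_k,\xi_k)$ converge to some $(x_*,u_*,\xi_*)$. By Lemma~\ref{frozen} we may assume that $W_k=(V(Dv_k)-V(\xi_k))/E_k$ converges to some $W$, in $L^2(U_*/4)$ and almost everywhere.

Let $a_k$ be the frozen fields. By \eqref{V}, both $(Dv_k-\xi_k)/E_k$ and $(a_k(Dv_k)-a_k(\xi_k))/E_k$ are bounded by $c_\Lambda(|W_k|+|W_k|^\kappa)$, where $\kappa=\max\{2/p,2-2/p\}<2$. So they converge in $L^1$. The limits are $Dw=DV(\xi_*)^{-1}W$ and $D_za(x_*,u_*,\xi_*)Dw$, where $w=0$ on $\Gamma$ in the boundary case. Thus $w$ solves an elliptic system with constant coefficients, and $\|Dw\|_{L^2}\le c_\Lambda$. Linear theory gives $|W(x)-W(0)|\le c_\Lambda|x|$ on $U_*/8$, and $W(0)\in Z_{U_*}$. Hence $\limsup_k E_{v_k}(\theta U_*)/E_k\le c_\Lambda\theta$, which proves the claim.

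With Lemma~\ref{comp} we can therefore fix $\theta$ such that
\begin{equation}\label{decay}
E(\theta U)\le\tfrac12E(U)+C\omega(r)
\end{equation}
whenever $S+|\bar u|\le\Lambda+1$ and $E+r$ is small. From now on $C$ may depend on $\Lambda$.

\emph{Step 2: Iteration.} For $y\in U/4$ we define nested admissible sets $U_k(y)\subset U$, $k\ge0$. If $U$ is of interior type, let $U_k(y)=B_{\theta^kr/2}(y)$. Otherwise let $U_k(y)=U((y',0),\theta^kr/2)$ as long as $\theta^kr\ge4y_n$, and $U_k(y)=B_{\theta^kr/4}(y)$ afterwards. We use \eqref{nest} for the passage to $U_0(y)$ and for the one change of type, and \eqref{decay} in all other steps. Induction gives
\[E(U_k(y))\le Ce_k,\qquad e_k:=2^{-k}E(U)+\sum_{j<k}2^{j-k}\omega(\theta^jr).\]
Indeed, by the Dini condition $\sum e_k$ is as small as we wish if $\eps_\Lambda$ is small. So \eqref{nest} keeps the hypotheses of \eqref{decay} in force.

It follows that $\zeta_k(y)=V(\xi_{U_k(y)})$ converges uniformly in $y$, and the limit equals $V(Du(y))$ almost everywhere. If $|y-\bar y|\le\theta^kr/8$, then $U_k(y)$ and $U_k(\bar y)$ both contain $B_{\theta^kr/8}(y)\cap\{x_n>0\}$. Thus $|\zeta_k(y)-\zeta_k(\bar y)|\le Ce_k$, and the limit is uniformly continuous.
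\end{proof}

\section{The proofs of Theorems~\ref{A} and~\ref{B}}

\subsection{Summation over a grid}

Let $m=n-1$ in the boundary case, where we identify $\R^m$ with $\Gamma$, and let $m=n$ in the interior case. Let $1/\theta\ge8$ be an integer. The cubes of generation $k$ are the half-open cubes of side $\theta^k$ in the standard grid of $\R^m$. Each has $\theta^{-m}$ children. We write $I_k(x)$ for the one containing $x$.

To a cube $I$ of generation $k$ with center $x_I$ we attach $U_I=U(x_I,r_k)$, where $r_k=8n\theta^k$. We only consider cubes for which $U_I$ is admissible, of boundary type if $m=n-1$ and of interior type if $m=n$. We abbreviate $E(I)=E(U_I)$, and similarly $S(I)$ and $\delta(I)$. The sets $U_{I'}$ of the children $I'$ of $I$ lie in $U_I/4$, and their overlap is bounded by $c(n)$.

\begin{proposition}\label{step}
There is $c_*$, independent of $\theta$, and there are $\delta_\theta>0$ and $c_\theta$ such that $\delta(I)\le\delta_\theta$ implies
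\[\Big(\sum_{I'\text{ child of }I}E(I')^2\Big)^{1/2}\le c_*\theta^{1-n/2}E(I)+c_\theta\,\omega(\delta(I))S(I).\]
\end{proposition}

\begin{proof}
Let $v$ be the frozen solution for $U_I$. By Lemma~\ref{frozen} and Poincar\'e's inequality,
\[\sum_{I'}E_v(U_{I'})^2\le c\,r_{k+1}^2\sum_{I'}\|D[V(Dv)]\|^2_{2,U_{I'}}\le c\,\theta^{2-n}E(I)^2 .\]
In the boundary case we have used that the component of $V(Dv)$ orthogonal to $Z_{U_I}$ vanishes on $\Gamma$. Moreover,
\[\sum_{I'}\|V(Du)-V(Dv)\|^2_{2,U_{I'}}\le c\,\theta^{-n}\|V(Du)-V(Dv)\|^2_{2,U_I/4}.\]
It remains to apply Lemma~\ref{comp} with $\eps=\theta$.
\end{proof}

By Proposition~\ref{epsreg}, a point $x$ is regular if
\begin{equation}\label{crit}
\sup_kS(I_k(x))<\infty\qquad\text{and}\qquad E(I_k(x))\to0 .
\end{equation}
Here the required bound for $|\bar u|$ follows from the last inequality in \eqref{nest}.

\subsection{Dini coefficients}

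\begin{proof}[Proof of Theorem~\ref{A}]
Let $m=n-1$, and fix $\theta$ with $c_*\theta^{1/2}\le\frac12$. By \eqref{dens} with $t=n-1$, almost every $x$ in the flat part of $\partial\mathcal D$ satisfies $S(I_k(x))^2\le1/r_k$ for large $k$. This means
\begin{equation}\label{good}
\delta(I_k(x))\le r_k^{1-1/p}.
\end{equation}
Fix a cube $I_0$ of a generation $k_0\ge0$ with $r_{k_0}^{1-1/p}\le\delta_\theta$. Let $A$ be the set of $x\in I_0$ which satisfy \eqref{good} for all $k\ge k_0$. There are countably many such cubes, so it suffices to show that almost every point of $A$ is regular.

Let $\mathcal G_k$, $k\ge k_0$, be the family of cubes of generation $k$ which meet $A$. For $I\in\mathcal G_k$ let $S^*(I)$ be the maximum of $S(J)$ over all cubes $J$ with $I\subset J\subset I_0$. Put
\[e(I)=\frac{E(I)}{S^*(I)},\qquad a_k=\Big(\sum_{I\in\mathcal G_k}\theta^{k(n-1)}e(I)^2\Big)^{1/2}.\]
We divide the estimate of Proposition~\ref{step} by $S^*(I)$, and use $S^*(I')\ge S^*(I)\ge S(I)$. Minkowski's inequality then gives
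\[a_{k+1}\le c_*\theta^{1/2}a_k+c_\theta\,\omega\big(r_k^{1-1/p}\big)\le\tfrac12a_k+c_\theta\,\omega\big(r_k^{1-1/p}\big).\]
By the Dini condition, $\sum a_k<\infty$. Since $\int_Ae(I_k(x))\,d\Hm^{n-1}\le a_k$, we have $\sum_ke(I_k(x))<\infty$ for almost every $x\in A$. For such $x$, \eqref{nest} gives
\[S^*(I_{k+1}(x))\le S^*(I_k(x))\big(1+c_\theta e(I_k(x))\big).\]
Hence $S^*(I_k(x))$ is bounded, and \eqref{crit} holds.
\end{proof}

\subsection{H\"older coefficients}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $m\in\{n-1,n\}$ and $q=\max\{2,\,2m/(n-2+2\alpha)\}$. Then $d_m=(n-2)q/2\ge m-\alpha q$. Fix $d>\max\{d_m,n-p\}$. Choose $\beta\in(0,\alpha)$ and $d''$ such that
\[d':=\max\{d_m,m-\beta q\}<d''<d .\]
We consider the quantity $\Phi(I)=E(I)+\delta(I)^\beta S(I)$. Note that $\delta^\beta S=r^\beta S^{1+2\beta/p}$. So \eqref{nest} and $E\le S$ give, for every child $I'$ of $I$,
\[\delta(I')^\beta S(I')\le c\,\theta^\beta\delta(I)^\beta S(I)+c_\theta\,\delta(I)^\beta E(I).\]
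We combine this with Proposition~\ref{step}, using $q\ge2$. If $\delta(I)\le\delta_\theta$, then
\[\Big(\sum_{I'}\Phi(I')^q\Big)^{1/q}\le\Big(c\,\theta^{1-n/2}+c\,\theta^{\beta-m/q}+c_\theta\big(\delta(I)^{\alpha-\beta}+\delta(I)^\beta\big)\Big)\Phi(I).\]
The first two terms in the bracket are at most $c\,\theta^{-d'/q}$. Hence we can fix $\theta$, and then $\delta_1>0$, such that
\begin{equation}\label{tree}
\sum_{I'}\Phi(I')^q\le\theta^{-d''}\Phi(I)^q\qquad\text{whenever }\delta(I)\le\delta_1 .
\end{equation}

By \eqref{dens} with $t=\max\{n-p,0\}$, we have $\delta(I_k(x))\to0$ for $\Hm^d$-almost every $x$. Fix a cube $I_0$ of generation $k_0$, and let $A$ be the set of $x\in I_0$ with $\delta(I_k(x))\le\delta_1$ for all $k\ge k_0$. Define $\mathcal G_k$ as before. Iterating \eqref{tree} gives $\sum_{I\in\mathcal G_k}E(I)^q\le C\theta^{-kd''}$.

Choose $\eps>0$ with $d''+\eps q<d$. At most $C\theta^{-k(d''+\eps q)}$ cubes $I\in\mathcal G_k$ satisfy $E(I)>\theta^{k\eps}$. The $d$-th powers of the diameters of all these cubes are summable. So $\Hm^d$-almost every $x\in A$ lies in only finitely many of them. For such $x$ we have $\sum_kE(I_k(x))<\infty$, and \eqref{nest} yields \eqref{crit}.
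\end{proof}

\section{Optimality: the proof of Theorem~\ref{C}}

From now on $p=2$. We write $B_r^+=B_r\cap\{x_n>0\}$.

\subsection{The Dini condition}

The following is a boundary variant of well-known linear examples, compare \cite{JMV}. Let $\eta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$, and zero on $[1,\infty)$. Put $g(t)=\int_t^\infty\eta(s)\omega(s)\,ds/s$, so that $g(t)\to\infty$ as $t\to0$. Then $u_*(x)=x_ng(|x|)$ satisfies $\Delta u_*=\diverg f_*$ in $\{x_n>0\}$, where
\[f_*(x)=x_nD[g(|x|)]+\frac{x_n\,x}{|x|^{n+1}}\int_0^{|x|}s^{n-1}g'(s)\,ds .\]
Concavity of $\omega$ gives $|f_*|+|x||Df_*|\le c\,\omega(|x|)$. Hence $f_*$ has modulus of continuity $c\,\omega$.

Let $(y_j)$ be dense in $\Gamma\cap B_1$, and put $u=\sum2^{-j}u_*(\cdot-y_j)$ and $f=\sum2^{-j}f_*(\cdot-y_j)$. Take a smooth domain with $B_3^+\subset\Omega\subset\{x_n>0\}$, and $a(x,z)=z-f(x)$. Then $u\in W_0^{1,2}(\Omega)\cap L^\infty$ is a weak solution, and $u(y_j+te_n)/t\ge2^{-j}g(t)\to\infty$ as $t\to0$. So all of $\Gamma\cap B_1$ is singular. This proves (i).

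\subsection{A point singularity with almost critical blow-up}

Let $n\ge3$, and let $X$ be either $\R^n$ or $\{x_n\ge0\}$. A \emph{$\gamma$-pair} $(w,\sigma)$ consists of smooth maps on $X\setminus\{0\}$, with values in a separable Hilbert space $H$ and in $H^n$, such that
\begin{itemize}
\item $w$ and $\sigma$ are positively homogeneous of degrees $1-\gamma$ and $-\gamma$;
\item $\diverg\sigma=0$, and $w=0$ on $\partial X$.
\end{itemize}
Put $\hat x=|x|^{-1-\gamma}x$. Then $Dw(x)=Z(\hat x)$ and $\sigma(x)=\Sigma(\hat x)$ with positively $1$-homogeneous Lipschitz maps $Z,\Sigma$ on $X$. The forms
\[Q(\hat x,\hat y)=\big(\Sigma(\hat x)-\Sigma(\hat y)\big)\cdot\big(Z(\hat x)-Z(\hat y)\big)\]
add up under direct sums of pairs.

\begin{lemma}\label{pair}
Let $\mathcal I\subset(0,\frac{n-2}2)$ be a compact interval. There are $N_0$, $c>0$ and $\gamma$-pairs $(w_\gamma,\sigma_\gamma)$ with $H=\R^{N_0}$, depending smoothly on $\gamma\in\mathcal I$, such that $Q(\hat x,\hat y)\ge c|\hat x-\hat y|^2$ on $X\times X$.
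\end{lemma}

\begin{proof}
All constants below are uniform in $\gamma\in\mathcal I$. Put $\mu=1/(n-1-\gamma)$.

\emph{Step 1: A pair supported in a half-space.} For $x_n>0$ write $x=x_n(\zeta,1)$ with $\zeta\in\R^{n-1}$. Let $G(\zeta)\in H=L^2(\R^{n-1})$ be the normalized multiple of $e^{-|\cdot-\zeta|^2}$, so that $G(\zeta)\cdot G(\bar\zeta)=e^{-|\zeta-\bar\zeta|^2/2}$. Put $\chi(\zeta)=e^{-\eps\jb\zeta}$, $Y=\chi G$ and
\[w=x_n^{1-\gamma}Y(\zeta),\qquad\sigma=x_n^{-\gamma}\big[(\nabla Y(\zeta),0)-\mu\,\Delta Y(\zeta)\otimes(\zeta,1)\big].\]
Then $\diverg\sigma=0$. All derivatives of $Y$ decay exponentially, so extension by zero gives a $\gamma$-pair on $\R^n$ which vanishes for $x_n\le0$.

For $y=y_n(\bar\zeta,1)$ and $h=\zeta-\bar\zeta$ we compute
\[\sigma(x)\cdot Dw(y)=(x_ny_n)^{-\gamma}\Big[\nabla Y(\zeta)\cdot\nabla Y(\bar\zeta)-\mu\,\Delta Y(\zeta)\cdot\big((1-\gamma)Y(\bar\zeta)+\nabla Y(\bar\zeta)h\big)\Big].\]
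Let $\rho=|h|^2$. For $\eps=0$ the square bracket equals
\[e^{-\rho/2}\big[(n-1-\rho)(1+\mu(1-\gamma))+\mu\rho(n+1-\rho)\big]=\mu\,g(\rho),\]
where
\[g(\rho)=e^{-\rho/2}\big(B+(1+2\gamma)\rho-\rho^2\big),\qquad B=(n-1)(n-2\gamma).\]
Since $2\gamma<n-2$, we have $\kappa:=2(1+2\gamma)/B<1$. Hence $g(\rho)\le Be^{-(1-\kappa)\rho/2}$, and so $g(0)-g(\rho)\ge c\min\{1,\rho\}$.

For $\eps>0$ all derivatives of $\log\chi$ are $O(\eps)$. By the product rule the square bracket equals $\mu\chi(\zeta)\chi(\bar\zeta)\big(g(\rho)+R(\zeta,\bar\zeta)\big)$ with $\|R\|_{C^2}\le c\eps$. Put $s=x_n^{-\gamma}\chi(\zeta)$ and $\bar s=y_n^{-\gamma}\chi(\bar\zeta)$, with the value $0$ outside the open half-space. Then
\begin{align*}
Q/\mu={}&g(0)(s-\bar s)^2+2s\bar s\,(g(0)-g(\rho))+(s-\bar s)\big(sR(\zeta,\zeta)-\bar sR(\bar\zeta,\bar\zeta)\big)\\
&+s\bar s\,\big(R(\zeta,\zeta)+R(\bar\zeta,\bar\zeta)-R(\zeta,\bar\zeta)-R(\bar\zeta,\zeta)\big).
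\end{align*}
The terms containing $R$ are bounded by $c\eps\big((s-\bar s)^2+s\bar s\min\{1,\rho\}\big)$. For small $\eps$ we therefore get
\[Q\ge c\big((s-\bar s)^2+s\bar s\min\{1,\rho\}\big)\ge0 .\]
Moreover, for every $t>0$,
\begin{equation}\label{cone}
Q(\hat x,\hat y)\ge c_t|\hat x-\hat y|^2\qquad\text{if }\hat x_n\ge t\max\{|\hat x|,|\hat y|\}.
\end{equation}
Indeed, normalize the maximum to $1$. Then $(s,\zeta)$ lies in a compact subset of $(0,\infty)\times\R^{n-1}$, and on the latter set $\hat x$ is a smooth function of $(s,\zeta)$. If $\bar s\le s/2$, then $Q\ge c_t$. Otherwise $Q\ge c_t\min\{1,|s-\bar s|^2+\rho\}$. In both cases \eqref{cone} follows.

If $X=\R^n$, the direct sum of the $2n$ rotated copies belonging to the half-spaces $\{\pm x_i>0\}$ satisfies $Q\ge c|\hat x-\hat y|^2$.

\emph{Step 2: The boundary.} Let $X=\{x_n\ge0\}$ and $k(x')=|x'|^{-1-\gamma}x'$. Let $\chi_0$ be smooth and $0$-homogeneous, equal to $1$ near $\Gamma\setminus\{0\}$ and to $0$ near the $x_n$-axis. Then
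\[w=\chi_0\,\big(x_nk-\tfrac16x_n^3\Delta k\big),\qquad\sigma=Dw-\mu\,\Delta w\otimes x\]
is a $\gamma$-pair, and $\Delta w=O(x_n^3)$. On $\Gamma$ we have $\Sigma(\hat x)=Z(\hat x)=\hat x\otimes e_n$. On $\Gamma\setminus\{0\}$ we also have $D\Sigma=DZ$. This differential is injective, because $D_eDw=(e_nD'k,\,D_{e'}k)$ for $e=(e',e_n)\in\R^n$, and $D'k$ is invertible.

Consequently there is $t>0$ such that $Q\ge t|\hat x-\hat y|^2$ whenever $\max\{\hat x_n,\hat y_n\}\le t\max\{|\hat x|,|\hat y|\}$. Otherwise take a sequence of counterexamples with $t\to0$ and $|\hat x|=1\ge|\hat y|$. Along a subsequence, $Q/|\hat x-\hat y|^2$ tends to $1$ if the two limit points differ, and to some $|DZ\,e|^2>0$ if they agree. This is a contradiction.

For all other points we have $Q\ge-C|\hat x-\hat y|^2$. By \eqref{cone}, the direct sum with a large multiple of the pair from Step~1 satisfies $Q\ge c|\hat x-\hat y|^2$ everywhere.

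\emph{Step 3: Finite dimension.} Let $\Pi_j$ be orthogonal projections of finite rank which tend strongly to the identity of $H$. The convergence is uniform on compact subsets of $H$. So the Lipschitz constants of $Z-\Pi_jZ$ and $\Sigma-\Pi_j\Sigma$ tend to zero, uniformly in $\gamma$. For large $j$ the pairs $(\Pi_jw,\Pi_j\sigma)$ have the required properties.
\end{proof}

For $\gamma>1$ the map $w_\gamma$ is unbounded, so we lower the exponent near the origin. If $P=(P_{kl})$ is antisymmetric in $k,l$, then the field $(\Div P)_k=\sum_lD_lP_{kl}$ is divergence free.

\begin{proposition}\label{profile}
Let $0<\gamma<\frac{n-2}2$ and $\gamma_0=\min\{\gamma,\frac14\}$. There are a Lipschitz, strongly monotone map $A_0\colon\R^{nN_0}\to\R^{nN_0}$ with $A_0(0)=0$, and smooth maps $w$ and $P$ on $X\setminus\{0\}$, $P$ antisymmetric, such that
\[A_0(Dw)=\Div P,\qquad w=0\text{ on }\partial X,\qquad|Dw(x)|\to\infty\text{ as }x\to0 .\]
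The maps $w$ and $P$ are homogeneous of degree $1-\gamma$ for $|x|\ge1$, and of degree $1-\gamma_0$ near $0$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{pair} with $\mathcal I=[\gamma_0,\gamma]$. For $\beta\in\mathcal I$ we have $\sigma_\beta=\Div P_\beta$ with $P_{\beta,kl}=(\sigma_{\beta,k}x_l-\sigma_{\beta,l}x_k)/(n-1-\beta)$. Choose a smooth function $\beta\colon\R\to\mathcal I$ with $|\beta'|+|\beta''|\le\eps$, equal to $\gamma$ on $[0,\infty)$ and to $\gamma_0$ near $-\infty$. With $t=\log|x|$, $\theta=x/|x|$ and $s=\exp(-\int_0^t\beta)$ define
\[w(x)=|x|\,s\,w_{\beta(t)}(\theta),\qquad P(x)=|x|\,s\,P_{\beta(t)}(\theta),\qquad\sigma=\Div P .\]
Now let $\hat x=s\theta$. Then $Dw(x)-Z_{\beta(t)}(\hat x)$ and $\sigma(x)-\Sigma_{\beta(t)}(\hat x)$ are of the form $\beta'(t)|\hat x|\,h(\beta(t),\theta)$ with smooth $h$. As functions of $\hat x$ they have Lipschitz constant $O(\eps)$.

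If $|\hat y|\le|\hat x|$, then replacing the exponent which belongs to $y$ by the exponent $\beta(t)$ of $x$ causes an error of at most $c\eps|\hat y|\log(|\hat x|/|\hat y|)\le c\eps|\hat x-\hat y|$. For small $\eps$ we conclude
\[(\sigma(x)-\sigma(y))\cdot(Dw(x)-Dw(y))\ge c|\hat x-\hat y|^2,\qquad|\sigma(x)-\sigma(y)|+|Dw(x)-Dw(y)|\le C|\hat x-\hat y| .\]
In particular $|Dw(x)|\ge c|\hat x|$. For small $\lambda>0$, the assignment $Dw(x)\mapsto Dw(x)-\lambda\sigma(x)$, $0\mapsto0$, is well defined and has Lipschitz constant less than $1$. By Kirszbraun's theorem it extends to a map $T$ on $\R^{nN_0}$ with the same constant. Put $A_0=(\Id-T)/\lambda$.
\end{proof}

\subsection{Nested lattices of singularities}

Let $m=n$ if $X=\R^n$, and $m=n-1$ if $X$ is the half-space. Let $0<d<m(n-2)/(n-2+2\alpha)$, and fix $\gamma<\frac{n-2}2$ with $d<m\gamma/(\alpha+\gamma)$. We construct a solution whose singular set contains a compact set $K\subset\R^m$ of dimension at least $d$. This proves (iii), and (ii) for $\alpha\le\frac12$.

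Take $A_0$, $w$, $P$ from Proposition~\ref{profile}. Let $N=2N_0$ and $A=A_0\oplus A_0$. Let $\Omega\subset X$ be a smooth bounded domain which contains the interior of $X\cap B_2$. Fix $\eta\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$. Fix a smooth function $\psi\colon\R\to[0,1]$ with $\psi=0$ on $(-\infty,\frac12]$ and $\psi=1$ on $[1,\infty)$, and a small $\eps>0$.

\emph{The generations.} Put $\Lambda_1=1$. Given $\Lambda_l$, choose $\kappa_l\in(0,1)$ with $|Dw|\ge2\Lambda_l$ on $X\cap\overline B_{\kappa_l}\setminus\{0\}$. For a small radius $r_l\le2^{-l}$ put
\[\lambda_l=r_l\,(2^{-l}r_l^\alpha)^{1/\gamma},\qquad\rho_l=\kappa_l\lambda_l .\]
Let $\mathcal Y_1=\{0\}$. For $l\ge2$, the children of $y\in\mathcal Y_{l-1}$ are the points $\bar y\in y+4r_l\mathbb Z^m$ with
\[B_{2r_l}(\bar y)\subset B_{\rho_{l-1}}(y)\setminus B_{\rho_{l-1}/2}(y),\]
and $\mathcal Y_l$ is the set of all children. For small $r_l$, all points of $\mathcal Y_{l-1}$ have the same number of children, and this number is at least $c(\rho_{l-1}/r_l)^m$. Since $d(1+\alpha/\gamma)<m$, we can fix $r_l$ so small that $\lambda_l\le r_l/4$ and, if $l\ge2$, $\#\mathcal Y_l\ge\rho_l^{-d}$. We call the sets $B_{r_l}(y)$, $y\in\mathcal Y_l$, the balls of generation $l$. Put
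\[b_l(x)=\sum_{y\in\mathcal Y_l}\eta\Big(\frac{x-y}{r_l}\Big)\lambda_l\,w\Big(\frac{x-y}{\lambda_l}\Big).\]
We place $b_l$ in the first copy of $\R^{N_0}$ for odd $l$, and in the second for even $l$. Define $P_l$ in the same way, with $P$ instead of $w$.

Let $\chi_l$ be a smooth cut-off function which equals $1$ on the annuli $\{\rho_l/2\le|x-y|\le\rho_l\}$, $y\in\mathcal Y_l$, and vanishes near $\mathcal Y_l$. With $t_l(x,z)=\chi_l(x)\psi(|z|/\Lambda_{l+1})$ set
\[C_l(x,z)=t_lDb_l(x),\qquad D_l(x,z)=A(Db_l(x))-A\big((1-t_l)Db_l(x)\big).\]
Both maps vanish for $|z|\le\Lambda_{l+1}/2$. They are Lipschitz with constant $c_l$ in $x$ and with constant $c_l/\Lambda_{l+1}$ in $z$, where $c_l$ does not depend on $\Lambda_{l+1}$. We may assume $|\chi_lDb_l|\le c_l$. Now we fix $\Lambda_{l+1}\ge\max\{2\Lambda_l,\,2^lc_l/\eps\}$. This completes the induction.

\emph{The set $K$.} Let $K=\bigcap_l\bigcup_{y\in\mathcal Y_l}\overline B_{r_l}(y)$. It is a Lebesgue null set. It carries the probability measure which gives equal mass, at most $\rho_l^d$ for $l\ge2$, to all balls of generation $l$. Let $x\in K$ and $\rho_{l+1}\le s<\rho_l$. Then $B_s(x)$ meets only one ball of generation $l$. If $s\le r_{l+1}$, it meets only one ball of generation $l+1$, and its mass is at most $\rho_{l+1}^d\le s^d$. Otherwise its mass is at most $c(s/\rho_l)^m\rho_l^d\le cs^d$. By the mass distribution principle, $\dim_\Hm K\ge d$.

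\emph{The solution.} We have $|b_l|\le cr_l$ and $\|Db_l\|_{L^2}+\|DP_l\|_{L^2}\le c2^{-l}$. So $u=\sum b_l$ is bounded and belongs to $W_0^{1,2}(\Omega,\R^N)$. It is smooth outside the closed set $\mathcal S=K\cup\bigcup_l\mathcal Y_l$.

Let $x\notin\mathcal S$ lie in a ball of generation $J\ge2$, but in none of generation $J+1$. Looking at the copy of $\R^{N_0}$ which carries $b_{J-1}$, we find
\begin{equation}\label{big}
|Du(x)|\ge2\Lambda_{J-1}-\sum_{l\le J-3}c_l\ge\Lambda_{J-1}.
\end{equation}
Hence $|Du(x)|\to\infty$ as $x$ approaches $K$. The same is clear at the centers. Thus $\Sing_{Du}=\mathcal S$, and the sets $\{x\in\overline\Omega\setminus\mathcal S:|Du(x)|\le j\}$ are compact.

\emph{The coefficients.} Put
\[\tilde a(x,z)=A\Big(z-\sum_lC_l(x,z)\Big)+\sum_lD_l(x,z).\]
For small $\eps$ this field is uniformly Lipschitz and strongly monotone in $z$, and $|\tilde a(x,z)-\tilde a(\bar x,z)|\le c|z||x-\bar x|$. For $x$ and $J$ as above we have $Db_l(x)=0$ if $l>J$, and $t_l(x,Du(x))=1$ if $l\le J-2$, by \eqref{big}. The maps $b_{J-1}$ and $b_J$ lie in different copies of $\R^{N_0}$. Therefore
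\[\tilde a(x,Du(x))=\sum_lA(Db_l(x)).\]
This identity also holds outside the balls of generation $2$.

The field $f_l=A(Db_l)-\Div P_l$ is supported in the annuli $\{r_l/2\le|x-y|\le r_l\}$, $y\in\mathcal Y_l$. By homogeneity and the choice of $\lambda_l$, we have $|f_l|+r_l|Df_l|\le c2^{-l}r_l^\alpha$. So $f=\sum f_l$ belongs to $C^{0,\alpha}$, and $\tilde a(\cdot,Du)-f=\sum\Div P_l$ is divergence free in $\Omega$.

\emph{Smoothing in $z$.} Let $\phi$ be a standard mollifier, and let $\epsilon\colon\R^{nN}\to(0,1]$ be smooth with small gradient. Put
\[a^\epsilon(x,z)=\int\tilde a\big(x,z+\epsilon(z)\zeta\big)\phi(\zeta)\,d\zeta .\]
This field satisfies (H1)--(H3), with constants independent of $\epsilon$. Let $h=a^\epsilon(\cdot,Du)-\tilde a(\cdot,Du)$ outside $\mathcal S$ and $h=0$ on $\mathcal S$. Then $|h|\le c\,\epsilon(Du)$.

By compactness there are $\delta_j>0$ and $N_j$, independent of $\epsilon$, such that $|h(x)-h(\bar x)|\le N_j|x-\bar x|$ whenever $|Du(x)|\le j$ and $|x-\bar x|\le\delta_j$. Choose $\epsilon$ such that
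\[2c\,\epsilon(z)\le\min\{\delta_j^\alpha,N_j^{-\alpha/(1-\alpha)}\}\qquad\text{for }|z|\ge j-1 .\]
If $j-1\le|Du(x)|\le j$ and $|Du(\bar x)|\ge|Du(x)|$ (possibly $\bar x\in\mathcal S$), one of the two bounds for $h$ gives $|h(x)-h(\bar x)|\le|x-\bar x|^\alpha$. Hence $h\in C^{0,\alpha}$. The coefficients $a(x,z)=a^\epsilon(x,z)-f(x)-h(x)$ satisfy (H1)--(H3), and $\diverg a(\cdot,Du)=0$, as required.

\subsection{Boundary singular sets of almost codimension two}

It remains to prove (ii) for $\alpha>\frac12$, when $d_{n-1}=n-2$. We do this with a quasilinear system. Let $X=\{x_n\ge0\}$ and $0<d<n-2$, and fix an integer $k\ge2$ with $1-1/k\ge\alpha$.

\emph{The Cantor set.} For small $\theta$ we can choose $J\in[\theta^{-d},\theta^{2-n})$ similarities $T_i(x)=\theta x+y_i$, $y_i\in\Gamma$, which map $\overline B_2$ onto disjoint subsets of $B_1$. Their attractor $K\subset\Gamma$ has dimension at least $d$, and $\lambda:=J\theta^{n-2}<1$. For a word $I=(i_1,\dots,i_l)$ put
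\[T_I=T_{i_1}\circ\dots\circ T_{i_l},\qquad|I|=l,\qquad r_I=\theta^l,\qquad F_I=F\circ T_I^{-1}.\]
Let $C=(X\cap\overline B_1)\setminus\bigcup_iT_i(B_1)$. The sets $T_I(C)$ cover $(X\cap\overline B_1)\setminus K$. Every compact set $M\subset(X\cap B_2)\setminus K$ has positive distance from $K$. So there is $\ell=\ell(M)$ with the following property:
\begin{equation}\label{ov}
T_I(M)\cap T_{I'}(M)\ne\emptyset\ \Longrightarrow\ \text{one word is a prefix of the other, and }\big||I|-|I'|\big|<\ell .
\end{equation}

\emph{A template.} Let $\psi\in C_c^\infty((\Gamma\cap B_2)\setminus K)$ equal $x_1$ near $C\cap\Gamma$. With a cut-off function $\eta$ of small support, equal to $1$ near $0$, put
\[\Psi=\eta(x_n)\sum_{j=0}^k\frac{(-1)^jx_n^{2j+1}}{(2j+1)!}\Delta^j\psi(x'),\qquad W^0=D_1\Psi,\qquad\Sigma^0=DW^0-(\Delta\Psi)e_1 .\]
Then $\diverg\Sigma^0=0$, $W^0=0$ on $\Gamma$, and $\Sigma^0-DW^0$ is $x_n^k$ times a smooth map. The function $q^0=\Sigma^0\cdot DW^0$ equals $(D_1\psi)^2$ on $\Gamma$. So $q^0\ge-cx_n$ on $X$ and $q^0\ge1-cx_n$ on $C$. By \eqref{ov} there is $c_1\ge1$ with
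\[\sum_{I'}r_{I'}^{-2}q^0_{I'}\ge r_I^{-2}(1-c_1x_n/r_I)\qquad\text{on }T_I(C).\]

Choose $0\le\phi\in C_c^\infty(B_2^+)$ with $(\lambda^{-1}-1)\phi\ge c_1$ on $C\cap\{x_n\ge1/(2c_1)\}$. The function
\[q^1=\lambda^{-1}\theta^{-2}\sum_i\phi\circ T_i^{-1}-\phi\]
has integral zero. Hence $q^1=(n-1)\diverg F$ for some $F\in C_c^\infty(B_2^+,\R^n)$. Let $W^1\in C_c^\infty(B_2^+,\R^n)$ equal $x$ near the support of $F$. Let $\Sigma^1$ have the rows $(\diverg F)e_j-D_jF$, $j=1,\dots,n$. These rows are divergence free, and $\Sigma^1\cdot DW^1=q^1$. Moreover,
\[\sum_Ir_I^{-2}q^1_I=(\lambda^{-1}-1)\sum_{|I|\ge1}r_I^{-2}\phi_I-\phi .\]
Put $W=(W^0,W^1)$ and $\Sigma=(\Sigma^0,\Sigma^1)$. Fix $\chi\in C_c^\infty(B_2\setminus K)$ with $\chi\ge0$ and $\chi=1$ on $C$. Let $M\subset(X\cap B_2)\setminus K$ be a compact set which contains the supports in $X$ of $W$, $\Sigma$, $\phi$ and $\chi$, and let $\ell=\ell(M)$.

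\emph{A linear system.} Let $u$ and $\sigma$ consist of $\ell$ blocks, the $j$-th being $\sum W_I$ and $\sum r_I^{-1}\Sigma_I$, summed over $|I|\equiv j\pmod\ell$. Within one block the supports are disjoint. Since $\sum_Ir_I^{n-2}=\sum_l\lambda^l<\infty$, we have $u\in W^{1,2}\cap L^\infty$, $\sigma\in L^2$ and $\diverg\sigma=0$, and $u=0$ on $\Gamma$. For all long words $I$ the estimates above give
\[\sigma\cdot Du\ge\tfrac12r_I^{-2},\qquad|\sigma|+|Du|\le c\,r_I^{-1}\qquad\text{on }T_I(C).\]
In particular $Du$ is unbounded near every point of $K$. Following Sou\v cek \cite{Sou}, we define near $K$
\[\mathcal A=\Id-\frac{Du\otimes Du}{|Du|^2}+\frac{\sigma\otimes\sigma}{\sigma\cdot Du}.\]
This matrix field is symmetric, bounded and uniformly positive definite, and $\mathcal ADu=\sigma$. It equals $\Id$ where $\sigma=Du$.

\emph{Dependence on the solution.} The \emph{type} of a word $I$ with $|I|\ge\ell$ consists of $|I|\bmod\ell$ and its last $\ell$ letters. By \eqref{ov}, the maps $r_IDu\circ T_I$ and $r_I\sigma\circ T_I$ on $M$ depend only on the type of $I$. Put $\varrho=x_n\chi$ and $\Theta(x)=\varrho(x)^k(1,x)\in\R^{1+n}$. For each of the finitely many types $t$ let
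\[v^t=\sum_{I\text{ of type }t}\Theta_I,\qquad\mathcal B^t=\frac{Dv^t\otimes Du}{|Du|^2}.\]
The supports in this sum are disjoint, and $Dv^t=\mathcal B^tDu$ near $K$. The map $v=(v^t)_t$ is bounded, lies in $W^{1,2}$ and vanishes on $\Gamma$.

Let $\pi_I=\chi_I^k/\sum_{I'}\chi_{I'}^k$, so that $\mathcal A-\Id=\sum_I\pi_I(\mathcal A-\Id)$ near $K$. For a long word $I$ of type $t$, both $(\pi_I(\mathcal A-\Id))\circ T_I$ and $\mathcal B^t\circ T_I$ have the form $\varrho^{k-1}G$ on $M$, with a Lipschitz map $G$ which depends only on $t$.

Every such product is a H\"older function of $\Theta$ with exponent $1-1/k$, and it vanishes where $\Theta=0$. Indeed, let $x,\bar x\in M$, $\varrho(x)\ge\varrho(\bar x)$ and $s=|\Theta(x)-\Theta(\bar x)|$. Then $\varrho(x)^k-\varrho(\bar x)^k\le s$ and $\varrho(x)^k|x-\bar x|\le3s$. Hence
\[|(\varrho^{k-1}G)(x)-(\varrho^{k-1}G)(\bar x)|\le cs^{1-1/k}+c\varrho(x)^{k-1}\min\{1,s\varrho(x)^{-k}\}\le cs^{1-1/k}.\]
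It follows that $\mathcal A=\hat{\mathcal A}(v)$ and $\mathcal B=\hat{\mathcal B}(v)$ near $K$, with maps which are $\alpha$-H\"older continuous on the range of $v$. We extend them to bounded $\alpha$-H\"older maps on the whole space. Composing with a nearest point projection, we can keep the values of $\hat{\mathcal A}$ in a compact convex set of positive definite matrices.

The pair $(u,v)$ solves near $K$ the system
\[\diverg\big(\hat{\mathcal A}(v)Du\big)=0,\qquad\diverg\big(\eps Dv-\eps\hat{\mathcal B}(v)Du\big)=0,\]
which satisfies (H1)--(H3) for small $\eps>0$. Finally, take a long word $I$ and a smooth domain with $T_I(B_1^+)\subset\Omega\subset T_I(B_2^+)$. Let $\zeta\in C_c^\infty(T_I(B_1))$ equal $1$ near $T_I(K)$. Then $(1-\zeta)(u,v)$ is a smooth boundary datum for $(u,v)$, and $T_I(K)\subset\partial\Omega$ is singular. The proof of Theorem~\ref{C} is complete.\qed

\section{Open questions}

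Theorem~\ref{C} concerns $p=2$ and $\alpha<1$. We do not know whether the bounds of Theorem~\ref{B} are optimal for $p\ne2$ or for $\alpha=1$.

In our examples $N$ and $L/\nu$ depend on $d$, and the systems are not variational. Better bounds may therefore hold for a fixed number of equations, for a fixed ellipticity ratio, or for minimizers. It also remains open whether, for $\alpha>\frac12$, the boundary dimension $n-2$ can be approached with coefficients independent of $u$.

\end{document}
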